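# Fixed points of $\ell_p$-nonexpansive maps in polynomial time, for every fixed $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p\in[1,\infty)$ we give a deterministic algorithm that finds an $\varepsilon$-approximate fixed point of a black-box $\ell_p$-nonexpansive map $f:[0,1]^d\to[0,1]^d$ in time polynomial in $d$ and $\log(1/\varepsilon)$. Such algorithms were known only for even integers $p$ and for $p=\infty$. For all other $p$, including $p=1$, the previous time bounds were exponential in $d$ or in $\log(1/\varepsilon)$. In a way that resembles the Minty principle for set optimization of Crespi, Hamel and Schrage, we compute *sets* that solve the fixed-point equation in a convexified sense, and then use a Minty inequality to locate the true solution.

## 1. Introduction

Let $f:[0,1]^d\to[0,1]^d$ satisfy $\|f(x)-f(x')\|_p\le\|x-x'\|_p$. An oracle returns $f(x)$ to a requested number of bits at any rational point $x$. The task is to find $x$ with $\|f(x)-x\|_p\le\varepsilon$.

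The contraction version is one of the original problems in the class CLS [DP], and its complexity was listed as open in [FGHS]. Extending [CLY1], Haslebacher, Lill, Schnider and Weber [HLSW] proved that polynomially many *queries* suffice for every $p$. They asked whether polynomial *time* can be achieved.

### Previous results

To my knowledge, the best time bounds with polylogarithmic dependence on $1/\varepsilon$ were as follows.

| Norm | Best previous bound |
|---|---|
| $p=2$ | Polynomial [STW, HKS] |
| $p$ an even integer | $\mathrm{poly}(d,p,\log(1/\varepsilon))$, by Daskalakis, Farina and Zhang [DFZ] |
| $p=\infty$ | Polynomial, by OpenAI (see Fearnley's exposition [Fe]), following a quasipolynomial bound [SF] |
| $p=1$ | Of order $\log^{\lceil d/2\rceil}(1/\varepsilon)$, by Chen, Li and Yannakakis [CLY2] |
| Other $p$ | Exponential in $d$ [FGMS, HLSW] |

The problem ARRIVAL reduces to the case $p=1$ [Ha]. Fan and Kim [FK] recently solved this special case in polynomial time.

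### The new result

**Theorem 1.** *Fix a rational $p\in[1,\infty)$, or any real $p\ge1$ whose digits are computable in polynomial time. There is a deterministic algorithm that, given $d$, $\varepsilon\in(0,1/2)$ and an oracle for an $\ell_p$-nonexpansive map $f:[0,1]^d\to[0,1]^d$, finds $x\in[0,1]^d$ with*
$$\|f(x)-x\|_p\le\varepsilon$$
*in $\mathrm{poly}(d,\log(1/\varepsilon))$ bit operations and oracle calls. For $p=1$ it makes $O(d^7\log^5(2d/\varepsilon))$ oracle calls.*

This is new for every $p$ that is not an even integer. Together with the result for $p=\infty$, it settles the polynomial-time question for every fixed $\ell_p$ norm. For a contraction with factor $1-\gamma_0$, running the algorithm with accuracy $\gamma_0\varepsilon$ gives a point within distance $\varepsilon$ of the fixed point.

The degree of the polynomial depends on $p$, and our bound on it grows as $p\downarrow1$ or $p\to\infty$. The case $p=1$ has its own algorithm. For even $p$, the result of [DFZ] remains stronger: it is polynomial in $p$ and allows general convex domains.

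### The idea and related work

Crespi, Hamel and Schrage [CHS] characterize solutions of set optimization problems by Minty inequalities. In their setting a solution is a *set* $M$, which is moved as if it were a point through the inf-translation
$$\hat f(x;M)=\operatorname{cl}\operatorname{co}\bigcup_{m\in M}f(m+x).$$
Differences of sets are residuals $\{z:B+z\subseteq A\}$, and they are examined one half-space at a time. Our constructions resemble these, and we too use Minty inequalities, though none of the theorems of [CHS].

For a vector field $H$, call $M$ a *set solution* if $0\in\operatorname{co}H(M)$. A single move may fail to correct all components of $H$. For each linear functional, however, some move improves that functional, and this is enough to correct a set solution.

For $p=1$ we carry a set solution along a regularization path by random translations. In $T$ steps it can travel a distance of order $T$, but it spreads by only about $\sqrt T$. We therefore end with a set solution of small diameter. The Minty inequality then shows that it brackets some coordinate of the fixed point.

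For $p>1$ we compute set solutions in small windows. These give inequalities for the fixed point, valid unless one of its coordinates is near the window. The main new step shows that this exception costs little as long as the approximate zeros are spread out in every coordinate. Once they are no longer spread out, a coordinate has been localized.

We also use Browder's regularization path [Bro], Carathéodory recombination [LL], Clarkson's reweighting [Cl], the ellipsoid against hope [PR], polynomial test functions as in [DFZ], far-field expansions [GR], and multiplicative weights [AHK]. Lemma 4 is in the spirit of Bruck's results on the near-convexity of approximate fixed-point sets [Bru].

## 2. Preliminaries

We may assume that $\varepsilon$ is a power of two. Put $L=\log(2d/\varepsilon)$ and $\gamma=\varepsilon/(4d)$. Let $\operatorname{clip}_I$ denote coordinatewise projection onto a box $I$. It is nonexpansive in every $\ell_p$ norm. On $\mathbb R^d$ define
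$$\Phi(x)=(1-\gamma)f(\operatorname{clip}_{[0,1]^d}x),\qquad F(x)=x-\Phi(x).$$
The map $\Phi$ is a $(1-\gamma)$-contraction, with a unique fixed point $y\in[0,1]^d$. Since $\|f(y)-y\|_p\le\gamma d$, every $x\in[0,1]^d$ satisfies
$$\|x-y\|_p\le\varepsilon/8\quad\Longrightarrow\quad\|f(x)-x\|_p\le\varepsilon/2.\tag{1}$$

All random variables below have finite support. The algorithms store their distributions explicitly and use no randomness.

## 3. The case $p=1$

### 3.1 Set solutions of small diameter

Let $N\ge1$ be an integer. Consider a map $G:\mathbb Z^d\to[-1,1]^d$ with the following two properties:
$$G_j(x+e_j)-G_j(x)\ \ge\ \sum_{i\ne j}|G_i(x+e_j)-G_i(x)|\quad\text{for all }x,j,\tag{D}$$
$$G_i(x)\le0\ \text{ if }x_i\le0,\qquad G_i(x)\ge0\ \text{ if }x_i\ge N.\tag{B}$$
For $\kappa>0$ put $H_\kappa(x)=G(x)+\kappa x$. Let $\mathcal E=\{\pm e_1,\dots,\pm e_d\}$, and let $B_1$ be the unit ball of $\ell_1$.

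**Lemma 2 (translation step).** *For every random $X\in\mathbb Z^d$,*
$$\mathbb EH_\kappa(X)+\kappa B_1\ \subseteq\ \operatorname{co}\{\mathbb EH_\kappa(X+e):e\in\mathcal E\}.$$
*In particular, if $\|\mathbb EH_\kappa(X)\|_1\le\kappa$, then there is a random $\xi\in\mathcal E$, independent of $X$, with $\mathbb EH_\kappa(X+\xi)=0$.*

*Proof.* We compare support functions. Given $w\ne0$, choose $j$ with $|w_j|=\|w\|_\infty$, and put $e=\operatorname{sgn}(w_j)e_j$. Property (D), applied at $x$ or at $x-e_j$, gives $\langle G(x+e)-G(x),w\rangle\ge0$ for every $x$. Therefore
$$\langle\mathbb EH_\kappa(X+e),w\rangle\ge\langle\mathbb EH_\kappa(X),w\rangle+\kappa\|w\|_\infty .$$
The right side is the support function of $\mathbb EH_\kappa(X)+\kappa B_1$ at $w$. ∎

In the language of [CHS], the residual of $\operatorname{co}H_\kappa(M+\mathcal E)$ by $\operatorname{co}H_\kappa(M)$ contains $\kappa B_1$.

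**Proposition 3.** *There is an absolute constant $C$ with the following property. Let $0<\delta\le1/2$ and $L_0=\ln(2dN/\delta)$, and suppose that*
$$D:=C\sqrt{dN}\,L_0^{3/2}\le N.$$
*In time $\mathrm{poly}(d,N,L_0)$, using $O(d^3NL_0)$ evaluations of $G$, one can compute a random $X\in\mathbb Z^d$ such that $\|\mathbb EG(X)\|_1\le\delta$ and the support of $X$ has $\ell_\infty$-diameter at most $D$.*

*Proof.* Put $\kappa_t=4d\,(1+\frac1{4dN})^{-t}$. Let $T=O(dNL_0)$ be the first index with $\kappa_T\le\delta/(8dN)$. Put $\beta=1+1/\lceil\sqrt T\rceil$ and $\lambda=\ln\beta$. Then $T\lambda^2\le1$ and $1/\lambda=O(\sqrt T)$.

Choose an integer $R\ge\lambda^{-1}\ln(6d/\kappa_T)$ with $R=O(\sqrt T L_0)$. For a suitable $C$ we have $2R\le D\le N$.

We construct $X_0,\dots,X_T$, each supported on at most $4d+1$ points, with means $\bar x_t$, such that
$$\|\mathbb EH_{\kappa_t}(X_t)\|_1\le\kappa_t/4,\tag{2}$$
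$$\mathbb E\,e^{\pm\lambda(X_{t,i}-\bar x_{t,i})}\le e^{t\lambda^2}\quad\text{for all }i.\tag{3}$$
Both conditions hold for $X_0=0$.

*Consequences of (2) and (3).* By Markov's inequality,
$$\Pr[\|X_t-\bar x_t\|_\infty>R]\le2d\,e^{1-\lambda R}\le\kappa_T.\tag{4}$$
Suppose $\bar x_{t,i}>2N$. Then (4) and (B) give $\mathbb EG_i(X_t)\ge-\kappa_T$. The $i$th component of $\mathbb EH_{\kappa_t}(X_t)$ thus exceeds $2N\kappa_t-\kappa_T\ge\kappa_t$, contradicting (2). The case $\bar x_{t,i}<-2N$ is symmetric. Hence
$$\|\bar x_t\|_1\le2dN.\tag{5}$$

*The step from $t$ to $t+1$.* By (2) and (5),
$$\|\mathbb EH_{\kappa_{t+1}}(X_t)\|_1\le\frac{\kappa_t}4+2dN(\kappa_t-\kappa_{t+1})=\frac{\kappa_t}4+\frac{\kappa_{t+1}}2\le\kappa_{t+1}.$$
So Lemma 2 applies. Evaluate $G$ at the $O(d^2)$ neighbors of the support of $X_t$, obtaining rational values $\widetilde G$ with $\ell_1$-error at most $\kappa_T/100$. Then do the following.

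1. **Translate.** By linear programming, find the distribution of an independent $\xi\in\mathcal E$ such that $X'=X_t+\xi$ satisfies
$$\|\mathbb E[\widetilde G(X')+\kappa_{t+1}X']\|_1\le\kappa_T/100.$$
Since $\xi_i\in[-1,1]$, Hoeffding's lemma gives $\mathbb Ee^{\pm\lambda(\xi_i-\mathbb E\xi_i)}\le e^{\lambda^2/2}$. By independence, the left side of (3) grows by at most this factor.

2. **Recombine.** By Carathéodory's theorem, replace $X'$ by a distribution on at most $4d+1$ of its support points, preserving the expectations of the $4d$ functions $\widetilde G_i(x)$, $x_i$, $\beta^{x_i}$, $\beta^{-x_i}$. This amounts to finding a basic solution of a rational linear program. It preserves both estimates of step 1.

3. **Round.** Round the probabilities to $O(T)$ bits, keeping their sum equal to one. Call the result $X_{t+1}$.

All support points satisfy $\|x\|_1\le T$. A change of size $u$ in total variation therefore changes $\mathbb EH_{\kappa_{t+1}}$ by $O(udT)$ and the mean by $O(uT)$. It multiplies each $\mathbb E\beta^{\pm X_i}$ by at most $1+u\beta^{2T}$. With a large enough constant in step 3, rounding adds at most $\kappa_T/8$ in (2) and costs a factor of at most $e^{\lambda^2/2}$ in (3). So both conditions hold at time $t+1$, and all numbers have polynomial length.

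*The output.* By (2) and (5), $\|\mathbb EG(X_T)\|_1\le3dN\kappa_T$. Let $X$ be $X_T$ conditioned on $\|X_T-\bar x_T\|_\infty\le R$. By (4),
$$\|\mathbb EG(X)\|_1\le\frac{3dN\kappa_T+d\kappa_T}{1-\kappa_T}\le8dN\kappa_T\le\delta.\qquad∎$$

### 3.2 Proof of Theorem 1 for $p=1$

Property (D) survives monotone reparametrization of each coordinate. We may therefore measure diameter in the quantiles of any weights we choose.

Let $\eta$ be the largest power of two with $3d\eta/\gamma\le\varepsilon/8$, and put $\delta=d\eta$. Choose $N=O(d^3L^3)$ so that $D\le N/(2d)$ in Proposition 3.

For each coordinate, divide $[0,1]$ into closed cells of length $\eta$, each with initial weight $1$. For a grid point $t$, let $W_i(t)$ be the fraction of the weight of coordinate $i$ carried by the cells inside $[0,t]$. Repeat the following round.

1. For an integer $k\ge0$, let $\varphi_i(k)$ be the largest grid point $t\in[0,1]$ with $W_i(t)\le k/N$. For $k<0$ put $\varphi_i(k)=0$. Let $\varphi(x)=(\varphi_i(x_i))_i$ and $G=F\circ\varphi$.
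2. Obtain $X$ from Proposition 3 and put $P=\varphi(X)$. Let $\prod_i[a_i,b_i]$ be the smallest box containing the support of $P$.
3. Estimate $\|f(\mathbb EP)-\mathbb EP\|_1$ to within $\varepsilon/4$. If the estimate is at most $3\varepsilon/4$, output $\mathbb EP$.
4. Otherwise, for each $i$, double the weights of the cells contained in $[a_i+\eta,b_i]$.

Any output is clearly correct.

*Proposition 3 applies.* Each $\varphi_i$ is nondecreasing, equals $0$ for $k\le0$, and equals $1$ for $k\ge N$. Since $\Phi$ takes values in the unit cube, $|G_i|\le1$ and (B) holds. For $t\ge0$, the vector $v=\Phi(x+te_j)-\Phi(x)$ has $\|v\|_1\le t$. Hence $t-v_j\ge\sum_{i\ne j}|v_i|$, which gives (D).

*In a round that does not stop, $y_i\in(a_i+\eta,b_i)$ for some $i$.* Suppose not. Put $s_i=1$ if $y_i\le a_i+\eta$. Otherwise $y_i\ge b_i$, and we put $s_i=-1$. Every $x$ in the box satisfies $\langle x-y,s\rangle\ge\|x-y\|_1-2d\eta$. This gives the Minty inequality
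$$\langle F(x),s\rangle=\langle x-y,s\rangle-\langle\Phi(x)-\Phi(y),s\rangle\ge\gamma\|x-y\|_1-2d\eta .$$
The same $s$ works on the whole support of $P$. Taking expectations,
$$\gamma\|\mathbb EP-y\|_1\le\delta+2d\eta=3d\eta .$$
By (1), the round stops, a contradiction.

*The number of rounds.* Let $k\le k'$ be the extreme values of $X_i$, so that $a_i=\varphi_i(k)$ and $b_i=\varphi_i(k')$. If any cell of coordinate $i$ is doubled, then $W_i(a_i+\eta)>k/N$ and $W_i(b_i)\le k'/N$. So the doubled cells carry a fraction at most $D/N\le1/(2d)$ of the weight.

Fix a cell containing $y_i$ for each $i$, and consider the product of the $d$ relative weights of these cells. It starts at $\eta^d$ and never exceeds $1$. Each round that does not stop multiplies it by at least
$$2\left(1+\tfrac1{2d}\right)^{-d}\ge2/\sqrt e>1.2 .$$
Hence there are $O(dL)$ rounds.

Each weight function is piecewise constant with $O(dL)$ pieces, so $\varphi$ can be evaluated in polynomial time. The number of oracle calls is $O(dL\cdot d^3NL)=O(d^7L^5)$. ∎

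## 4. The case $1<p<\infty$

In this section, implied constants and degrees of polynomials may depend on $p$. Let $\psi(t)=|t|^{p-1}\operatorname{sgn}t$, applied coordinatewise to vectors. Put
$$\alpha=\min(1,p-1),\qquad\omega=\max(1,p-1).$$
Fix an integer $K=K(p)\ge1$ such that, for $|s|,|t|\le4$,
$$|\psi(t)|\le K,\qquad|s-t|^\omega/K\le|\psi(s)-\psi(t)|\le K|s-t|^\alpha.\tag{6}$$

A continuous map $H:\mathbb R^d\to\mathbb R^d$ is *accretive* if
$$\langle H(x)-H(x'),\psi(x-x')\rangle\ge0\quad\text{for all }x,x'.$$
It is *strongly accretive* if the left side is always at least $\|x-x'\|_p^p$. When $H(x')=0$, these are Minty inequalities. By Hölder's inequality,
$$\langle F(x)-F(x'),\psi(x-x')\rangle\ge\gamma\|x-x'\|_p^p.\tag{7}$$

For any box $I$, Brouwer's theorem gives a point $m=\operatorname{clip}_I(m-H(m))$, which we call a *box solution*. If $H_i(m)>0$, then $m_i$ is the lower endpoint of the $i$th side. If $H_i(m)<0$, it is the upper endpoint. Box solutions are used only in the analysis.

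In algorithmic statements, $H$ can be evaluated to any requested accuracy, and we know an integer $\Lambda\ge1$ bounding $\|H\|_\infty$ on $[-2,2]^d$. Small parameters are taken to be powers of two. Approximations are rounded to the number of bits that their accuracy requires.

### 4.1 Interpolation and window inequalities

**Lemma 4 (interpolation).** *Let $H$ be accretive. Given finitely many $z^k\in[-1,1]^d$ and $\theta_k\ge0$, put $h_i(t)=\sum_k\theta_k\psi(t-z_i^k)$. Suppose that the box $I=\prod_i[l_i,u_i]\subseteq[-2,2]^d$ satisfies $h_i(l_i)\le-\nu$ and $h_i(u_i)\ge\nu$ for all $i$, where $\nu>0$. Then some $m\in I$ satisfies*
$$\nu\|H(m)\|_1\le K\sum_k\theta_k\|H(z^k)\|_1.$$

*Proof.* Let $m$ be a box solution. By the sign conditions and accretivity,
$$-\nu\|H(m)\|_1\ge\sum_k\theta_k\langle H(m),\psi(m-z^k)\rangle\ge\sum_k\theta_k\langle H(z^k),\psi(m-z^k)\rangle.$$
Now apply (6). ∎

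The next lemma is the ellipsoid against hope [PR], in the form we need.

**Lemma 5.** *Let $0<\delta<Q$. Suppose that for any rational $w\in\mathbb R^n$ with $\|w\|_2\le1$, a subroutine returns a rational vector $v$ with $\|v\|_2\le Q$ and $\langle v,w\rangle\le\delta$. With $\mathrm{poly}(n,\log(2Q/\delta))$ calls and polynomial overhead, one can find a convex combination of the returned vectors with $\ell_\infty$-norm at most $4\delta$.*

*Proof.* Run the central-cut ellipsoid method [GLS, §3.2], starting from the unit ball. If the center $w$ lies outside that ball, separate it from the ball. Otherwise obtain $v$, stop if $v=0$, and keep the half-space $\{w':\langle v,w'\rangle\ge\langle v,w\rangle\}$. The ellipsoid always contains
$$S=\{w':\|w'\|_2\le1,\ \langle v,w'\rangle\ge\delta\text{ for every returned }v\}.$$
Stop when its volume is less than that of a ball of radius $\delta/Q$.

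Suppose the convex hull of the returned vectors has Euclidean distance greater than $4\delta$ from $0$. Then $Q>4\delta$, and some unit vector $u$ has $\langle v,u\rangle>4\delta$ for all returned $v$. So $S$ contains the ball of radius $\delta/Q$ about $u/2$, a contradiction. A linear program now finds the required combination. ∎

Given $c$ and $r$, call a point $z$ *clear* if $|z_i-c_i|\ge2r$ for **every** $i$.

**Lemma 6 (window inequality).** *Given rational $c\in[-1,1]^d$ and $r\in(0,1/2]$, one can compute numbers $a_i,b_i\ge0$ with the following property. Put*
$$g_i(t)=a_i\psi(c_i-r-t)-b_i\psi(c_i+r-t),\qquad g(z)=\sum_ig_i(z_i).$$
*There is a random $X\in c+[-r,r]^d$ such that every clear $z\in[-2,2]^d$ satisfies*
$$g(z)\ge\mathbb E\langle H(X),\psi(X-z)\rangle-r.$$
*The running time is polynomial in $d$, $\log\Lambda$ and the lengths of $c$ and $r$.*

*Proof.* Fix a degree $n$ and a tolerance $\delta$. Consider pairs $(u,\chi)\in[-1,1]^d\times\{-1,0,1\}^d$ such that $u_i=\chi_i$ whenever $\chi_i\ne0$. To each pair associate the vector
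$$v(u,\chi)=\big((H_i(c+ru)+\Lambda\chi_i)\,u_i^k\big)_{1\le i\le d,\ 0\le k\le n}.$$
Given $w$ with $\|w\|_2\le1$, form the polynomials $w_i(t)=\sum_kw_{ik}t^k$. For each $i$ proceed as follows.

- If $w_i(-1)\ge0$, take $u_i=\chi_i=-1$.
- Otherwise, if $w_i(1)\le0$, take $u_i=\chi_i=1$.
- Otherwise take $\chi_i=0$, and find an approximate root $u_i$ of $w_i$ by bisection.

In the first two cases, coordinate $i$ contributes at most $0$ to $\langle v,w\rangle$. In the third, its contribution can be made at most $\delta/(2d)$. Apply Lemma 5 to rational approximations of these vectors with Euclidean error at most $\delta/2$. This gives a random pair $(u,\chi)$ with $\|\mathbb Ev\|_\infty\le5\delta$. Put
$$X=c+ru,\qquad a_i=\Lambda\Pr[\chi_i=-1],\qquad b_i=\Lambda\Pr[\chi_i=1].$$

If $z$ is clear, the binomial series gives
$$\psi(X_i-z_i)=\psi(c_i-z_i)\Big(1+\frac{ru_i}{c_i-z_i}\Big)^{p-1}=\sum_{k\ge0}q_{ik}u_i^k,\qquad|q_{ik}|=O(2^{-k}).$$
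Consequently,
$$\mathbb E\langle H(X),\psi(X-z)\rangle-g(z)=\sum_i\mathbb E\big[(H_i(X)+\Lambda\chi_i)\psi(X_i-z_i)\big]=O(d\delta+d\Lambda2^{-n}).$$
Take $\delta$ to be a small multiple of $r/d$, and take $n=O(\log(d\Lambda/r))$. ∎

### 4.2 Finding a zero from two separated approximate zeros

**Proposition 7.** *Let $H$ be strongly accretive, with a zero $z^0\in[-1,1]^d$. We are given $B\ge1$, numbers $\tau,\rho\in(0,1)$, and rational points $\hat z^+,\hat z^-$ with*
$$|\hat z_i^+-\hat z_i^-|\ge3\tau\quad\text{for every }i.$$
*Suppose there exist $z^\pm\in[-1,1]^d$ with $\|z^\pm-\hat z^\pm\|_\infty\le\tau$ and $\|H(z^\pm)\|_1\le B$. Then $z^0$ can be computed to $\ell_\infty$-accuracy $\rho$ in time $\mathrm{poly}(d,B,1/\tau,1/\rho,\log\Lambda)$.*

It is essential that $\Lambda$ enters only through its logarithm. We keep these hypotheses throughout this subsection.

The first lemma replaces a point that is not clear by a nearby clear point. The bound on $H$ at the new point does not depend on $r$.

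**Lemma 8 (sidestep).** *There is $C_1=\mathrm{poly}(d,B,1/\tau)$, with $C_1\ge1$, such that for every $c$, every $0<r\le1/C_1$ and every $z\in\{z^0,z^+,z^-\}$, some clear point $m$ satisfies*
$$\|m-z\|_\infty\le C_1r,\qquad\|H(m)\|_1\le C_1.$$

*Proof.* Choose $Q=\mathrm{poly}(d,1/\tau)$, with $Q\ge1$, such that $3K^2(4/Q)^\alpha<\tau^\omega/(3dK)$. Assume $r\le1/Q$, and put
$$\vartheta=\frac{(Qr)^{p-1}}{2K},\qquad\nu=\frac{\vartheta\tau^\omega}{6dK},\qquad J_i=[z_i-Qr,\ z_i+Qr].$$
For $s\in\{0,\frac1{2d},\frac2{2d},\dots,1\}$ define
$$h_i^s(t)=\psi(t-z_i)+\vartheta\big(s\,\psi(t-z_i^+)+(1-s)\,\psi(t-z_i^-)\big).$$
This function is continuous and strictly increasing. It is at most $-\vartheta K$ at the left end of $J_i$ and at least $\vartheta K$ at the right end. Hence
$$I_i^s=\{t\in J_i:|h_i^s(t)|\le\nu\}$$
is an interval, and $h_i^s$ takes the values $-\nu$ and $\nu$ at its ends.

Since $|z_i^+-z_i^-|\ge\tau$, (6) gives $|h_i^s-h_i^{s'}|\ge3\nu$ on $J_i$ for $s\ne s'$. So, for fixed $i$, the intervals $I_i^s$ are pairwise disjoint.

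By (6) and the homogeneity of $\psi$, the increase of $h_i^s$ over a subinterval of $J_i$ of length at most $4r$ is at most
$$(Qr)^{p-1}K(4/Q)^\alpha+\vartheta K(4r)^\alpha\le3K^2\vartheta(4/Q)^\alpha<2\nu .$$
Thus each $I_i^s$ is longer than $4r$, and $(c_i-2r,c_i+2r)$ meets at most two of them.

There are $2d+1$ values of $s$. For at least one of them, every point of $\prod_iI_i^s$ is therefore clear. Lemma 4, applied to the accretive map $H-H(z)$, gives a point $m$ in this box with $\nu\|H(m)-H(z)\|_1\le2K\vartheta B$. Take $C_1\ge\max(Q,\ B+12dK^2B\tau^{-\omega})$. ∎

The algorithm keeps beliefs about all three points $z^0,z^+,z^-$. Put
$$U_i^0=[-1,1],\qquad U_i^\pm=[\hat z_i^\pm-\tau,\ \hat z_i^\pm+\tau]\cap[-1,1].$$
The intervals $U_i^+$ and $U_i^-$ are at distance at least $\tau$. For $k\in\{0,+,-\}$, let $\mu_i^k$ be a finitely supported probability measure on $U_i^k$. Given $\theta\in(0,1/3]$ and $s\in[0,1]$, define
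$$\theta_0=1,\qquad\theta_+=\theta(1+s),\qquad\theta_-=\theta(2-s),$$
$$\phi_i^k(t)=\int\psi(t-u)\,d\mu_i^k(u),\qquad h_i(t;s)=\sum_k\theta_k\phi_i^k(t).$$
The parameter $s$ lets us steer the window away from places where the beliefs are concentrated.

**Lemma 9 (steering).** *There is $R=\mathrm{poly}(d,1/\tau,1/\theta)$ such that, for all such measures and every $0<r\le\tau/2$, one can find $s\in[0,1]$ and $c\in[-1,1]^d$ satisfying, for all $i$,*
$$h_i(c_i-r;s)\le-r/R,\qquad h_i(c_i+r;s)\ge r/R,\qquad\sum_k\mu_i^k([c_i-3r,c_i+3r])\le Rr.$$
*The running time is polynomial in $R$, $1/r$ and the size of the measures.*

*Proof.* Let $c_i(s)\in[-1,1]$ be the unique zero of $h_i(\cdot\,;s)$. By Fubini's theorem and Markov's inequality, the set
$$E_i=\Big\{t\in[-1,1]:\sum_k\mu_i^k([t-4r,t+4r])>Rr\Big\}$$
has Lebesgue measure $|E_i|\le24/R$.

By (6), $|\phi_i^+-\phi_i^-|\ge\tau^\omega/K$ on $[-1,1]$. So the equation $h_i(t;s)=0$ has the unique real solution
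$$s=S_i(t):=-\frac{\phi_i^0(t)+\theta\phi_i^+(t)+2\theta\phi_i^-(t)}{\theta\,(\phi_i^+(t)-\phi_i^-(t))}.$$
The function $S_i$ is absolutely continuous, and $|S_i'|\le O(\theta^{-1}\tau^{-2\omega})\sum_k(\phi_i^k)'$ almost everywhere.

For measurable $E\subseteq[-1,1]$ and $|u|\le1$ we have $\int_E\psi'(t-u)\,dt=O(|E|^\alpha)$. Indeed, for $p\ge2$ the integrand is bounded, and for $p<2$ the integral is at most the integral over an interval of length $|E|$ centered at $u$. It follows that
$$|S_i(E_i)|\le\int_{E_i}|S_i'|=O(\theta^{-1}\tau^{-2\omega}R^{-\alpha}).$$
For polynomially large $R$ this is less than $1/d$. Then some $s^*\in[0,1]$ has $c_i(s^*)\notin E_i$ for all $i$.

By (6), $|c_i(s)-c_i(s')|^\omega\le2K^2|s-s'|$. Scan a grid of values of $s$ with spacing at most $(r/2)^\omega/(2K^2)$. For each, compute $c\in[-1,1]^d$ within $r/2$ of $c(s)$ by bisection, and test the third inequality. The test succeeds at the grid point nearest $s^*$, because there $\|c-c(s^*)\|_\infty\le r$.

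For any $s$, the interval $[c_i(s),c_i(s)+r/2]$ has distance at least $\tau/3$ from one of $U_i^+,U_i^-$. On $\tau/3\le|t|\le4$ we have $\psi'(t)=\Omega(\tau^\omega)$. Since $\theta_\pm\ge\theta$,
$$h_i(c_i+r;s)\ge h_i(c_i(s)+r/2;s)=\Omega(\theta\tau^\omega r).$$
For large enough $R$ this is the second inequality. The first is symmetric. ∎

**Proof of Proposition 7.** We use the multiplicative weights theorem [AHK]. For $n$ experts and $T$ rounds of payoffs in $[-Q,Q]$, a deterministic rule chooses a distribution on the experts before each round. For every payoff sequence, its total expected payoff is at least that of any fixed expert minus $O(Q\sqrt{T\log(2n)})$. The shortfall is called the regret.

*Parameters.* We choose them in the following order.

1. Take an integer $C_2=O(C_1)$ with $C_2\ge KC_1+1+2^p$.
2. Take the largest power of two $\theta$ with $3\theta KB\le\rho^p/2$.
3. Take $R$ from Lemma 9.
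4. Take an inverse-polynomial $r\le\min(1/C_1,\tau/2)$, specified below.

Note that $C_1,C_2,\theta,R$ do not depend on $r$. In each $U_i^k$ choose a grid of polynomial size whose spacing $\Delta$ satisfies $\Delta\le r$ and $K\Delta^\alpha\le r^2$. Let $\tilde z^k$ be $z^k$ rounded to these grids.

*The algorithm.* Run $3d$ copies of multiplicative weights, one on each grid. Their current distributions are the measures $\mu_i^k$.

In each round obtain $s$ and $c$ from Lemma 9, and then $g$ from Lemma 6. Put
$$A=\sum_i(a_i+b_i),\qquad\hat g_i(t)=g_i(t)+C_2(1+Ar^\alpha)\,\mathbf 1[|t-c_i|\le3r].$$
In copy $(k,i)$, the grid point $t$ receives payoff $\theta_k\hat g_i(t)/(1+A)$. These payoffs are bounded in absolute value by $K+C_2$, however large $A$ is.

*The payoff of the true points.* Let $z\in\{z^0,z^+,z^-\}$. If $z$ is clear, Lemma 6 and strong accretivity give
$$g(z)\ge\mathbb E\|X-z\|_p^p-K\|H(z)\|_1-r\ge\|c-z\|_\infty^p-K\|H(z)\|_1-O(r).$$
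If $z$ is not clear, take $m$ from Lemma 8. Apply (6), and then Lemma 6 at $m$, to get
$$g(z)\ge g(m)-AK(C_1r)^\alpha\ge-KC_1-r-AKC_1r^\alpha\ge\|c-z\|_\infty^p-C_2(1+Ar^\alpha).$$
In this case at least one indicator equals $1$ at the rounded point, which compensates for the last term.

Rounding changes $g$ by at most $Ar^2$. Since $H(z^0)=0$ and $\theta_++\theta_-=3\theta\le1$, we obtain
$$\sum_{k,i}\theta_k\hat g_i(\tilde z_i^k)\ge\|c-z^0\|_\infty^p-\frac{\rho^p}2-O(r)-2Ar^2.\tag{8}$$

*The expected payoff.* We have
$$\sum_k\theta_k\int g_i\,d\mu_i^k=a_ih_i(c_i-r;s)-b_ih_i(c_i+r;s).$$
So Lemma 9 gives
$$\sum_{k,i}\theta_k\int\hat g_i\,d\mu_i^k\le-\frac{Ar}R+C_2(1+Ar^\alpha)\,dRr.\tag{9}$$

Because $\alpha>0$, we can choose an inverse-polynomial $r$ such that
$$\frac1R-C_2dRr^\alpha-2r\ge r,\qquad O(r)+C_2dRr+r^2\le\frac{\rho^p}2,$$
where $O(r)$ is the term in (8). Subtract (9) from (8) and divide by $1+A$. The combined regret against the points $\tilde z^k$ in this round is then at least
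$$\frac{\|c-z^0\|_\infty^p-\rho^p}{1+A}+r^2.\tag{10}$$

*Conclusion.* For a polynomial number $T$ of rounds, the combined regret of all copies is at most $Tr^2$. This remains true when the updates use payoffs rounded to within $r^2/(12d)$.

Let $c^{(t)}$ and $A_t$ be the values in round $t$, and put $w_t=1/(1+A_t)$. Summing (10) gives
$$\sum_tw_t\|c^{(t)}-z^0\|_\infty^p\le\rho^p\sum_tw_t .$$
By convexity, the point $\sum_tw_tc^{(t)}/\sum_tw_t$ is within $\rho$ of $z^0$. ∎

### 4.3 Halving a side of the search box

**Proposition 10.** *Suppose that $y$ lies in a given rational box $\prod_i[o_i-w_i,o_i+w_i]\subseteq[0,1]^d$ with all $w_i>0$. One can find an index $j$ and a subinterval of the $j$th side, of half its length, that contains $y_j$. The running time is polynomial in $d$, $\log(1/\gamma)$ and the bit length of the box.*

*Proof.* **Rescaling.** Choose $\sigma$ with $1/\sigma=O(d)$ such that
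$$\sigma\le\frac1{8d},\qquad(4d\sigma)^{1/(p-1)}\le\frac1{10}.$$
Put $\zeta_i=w_i/\sigma$, $P(x)=(o_i+\zeta_ix_i)_i$ and $G_i(x)=\zeta_i^{p-1}F_i(P(x))$. By (7),
$$\langle G(x)-G(x'),\psi(x-x')\rangle\ge\gamma\sum_i\zeta_i^p|x_i-x_i'|^p.\tag{11}$$
The zero $x^*=P^{-1}(y)$ of $G$ lies in $[-\sigma,\sigma]^d$, so $\|x^*\|_p\le1/8$.

**Regularized zeros.** Let $\kappa>0$ and $q=\pm e_j/4$. Let $z$ be a box solution of $G(x)+\kappa(x-q)$ on $[-1,1]^d$. The sign conditions give $\langle G(z)+\kappa(z-q),\psi(z-x^*)\rangle\le0$. Hence, by (11),
$$\langle z-q,\psi(z-x^*)\rangle\le0.\tag{12}$$
Hölder's inequality yields $\|z-x^*\|_p\le\|q-x^*\|_p\le3/8$. Thus $\|z\|_p\le1/2$, so $z$ is interior and
$$G(z)+\kappa(z-q)=0.$$
By (11) this equation has only one solution. We denote it by $z^{j,\pm}(\kappa)$.

For $q=e_j/4$, (12) and Hölder's inequality give
$$\tfrac14\psi(z_j-x_j^*)\ge\|z-x^*\|_p^p-\|x^*\|_p\|z-x^*\|_p^{p-1}\ge-\|x^*\|_p^p\ge-d\sigma^p.$$
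The case $q=-e_j/4$ is symmetric. By the choice of $\sigma$,
$$z_j^{j,-}(\kappa)-\sigma/10\ \le\ x_j^*\ \le\ z_j^{j,+}(\kappa)+\sigma/10.\tag{13}$$

**The loop.** Choose inverse-polynomial numbers $\delta_0,\tau,\rho$, depending only on $d$ and $p$, in this order. We require $\tau\le1/10$, $\rho\le\sigma/10$ and
$$\delta_0\le\frac{(\sigma/2)^\omega}K,\qquad2dK(4\tau)^\alpha\le\frac{\delta_0}{8d},\qquad2K\rho^\alpha\le\frac{(\tau/2)^\omega}K.\tag{14}$$

We maintain points $\hat z^{j,\pm}$ within $\ell_\infty$-distance $\rho$ of the $2d$ points $z^{j,\pm}(\kappa)$. Start with $\kappa\ge\rho^{-1}\sup_{[-1,1]^d}\|G\|_\infty$, using the explicit bound $|F_i(x)|\le|x_i|+1$. For this $\kappa$ we may take $\hat z^{j,\pm}=\pm e_j/4$.

Stop if some $j$ satisfies
$$\hat z_j^{j,+}-\hat z_j^{j,-}\le\sigma/2.\tag{15}$$
In that case (13) confines $x_j^*$ to a known interval of length at most $0.9\sigma$. Its intersection with $[-\sigma,\sigma]$ lies in a subinterval of $[-\sigma,\sigma]$ of length $\sigma$ whose endpoints are multiples of $\sigma/16$. Return the corresponding interval for $y_j$.

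Otherwise halve $\kappa$ and update the approximations as described below.

By (11), each regularized zero $z$ satisfies
$$\gamma\zeta_j^p|z_j-x_j^*|^p\le\kappa\langle q-z,\psi(z-x^*)\rangle\le\kappa.$$
So (15) holds once $\kappa\le\gamma(\zeta_j\sigma/10)^p$. There are therefore polynomially many halvings, and $|\log\kappa|$ stays polynomially bounded.

**The update.** Suppose that (15) fails for every $j$. For each $q\in\{\pm e_j/4\}$ we must approximate the zero of the strongly accretive map
$$H(x)=2G(x)/\kappa+x-q.$$
The old regularized zeros satisfy $\|H(z^{j,\pm}(\kappa))\|_1\le3d$. They form $d$ pairs, each separated in one coordinate. To apply Proposition 7 we need a single pair separated in all coordinates.

For $t\in\{0,\dots,d\}^d$ define
$$\hat h_i^t(u)=\sum_j\Big[\big(1+\tfrac{t_j}d\big)\psi(u-\hat z_i^{j,+})+\big(1-\tfrac{t_j}d\big)\psi(u-\hat z_i^{j,-})\Big].$$
The coefficients are nonnegative and sum to $2d$. Let $v_i^t\in[-0.6,0.6]$ be the zero of this function. Then $\hat h_i^t(v_i^0)=(Mt)_i/d$, where
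$$M_{ij}=\psi(v_i^0-\hat z_i^{j,+})-\psi(v_i^0-\hat z_i^{j,-}).$$
We have $|M_{ij}|\le2K$. Since (15) fails, also $|M_{ii}|\ge\delta_0$.

Approximate each entry of $M$, to within $\delta_0/(8d^2)$, by a multiple of $\delta_0/(8d^2)$. Call the result $\widetilde M$. Given the other entries of $t$, at most one value of $t_i$ makes $|(\widetilde Mt)_i|<\delta_0/4$. For uniform $t$, the expected number of such rows is thus at most $d/(d+1)<1$.

The method of conditional expectations finds a $t$ with no such row. The conditional probabilities are computed by dynamic programming, since the partial sums of each row take polynomially many values. For this $t$ we have $|(Mt)_i|\ge\delta_0/8$ for all $i$. By (6),
$$\frac{\delta_0}{8d}\le|\hat h_i^t(v_i^0)-\hat h_i^t(v_i^t)|\le2dK|v_i^0-v_i^t|^\alpha.$$
By (14), $|v_i^0-v_i^t|\ge4\tau$ for all $i$. Compute $\hat z^+$ and $\hat z^-$ within $\tau/2$ of $v^t$ and $v^0$, respectively. They differ by at least $3\tau$ in every coordinate.

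Put $\nu=d(\tau/2)^\omega/K$. By (6), $\hat h_i^t$ is at most $-2\nu$ at $v_i^t-\tau/2$ and at least $2\nu$ at $v_i^t+\tau/2$. Replacing each $\hat z^{j,\pm}$ by $z^{j,\pm}(\kappa)$ changes these values by at most $2dK\rho^\alpha\le\nu$. Lemma 4 therefore gives a point $z^+$ within $\tau/2$ of $v^t$ with
$$\|H(z^+)\|_1\le B:=6d^2K/\nu=\mathrm{poly}(d).$$
The same argument with $t=0$ gives $z^-$ within $\tau/2$ of $v^0$.

All hypotheses of Proposition 7 now hold, and $\log\Lambda$ is polynomially bounded. So the new zero can be computed to accuracy $\rho$ in polynomial time. The parameters $B,\tau,\rho$ are the same at every halving, so errors do not accumulate. ∎

### 4.4 Proof of Theorem 1 for $1<p<\infty$

Put $\delta=\gamma\varepsilon/(8d)$. Starting from the unit cube, apply Proposition 10 until some side, say the $j$th, has length at most $\delta$. This takes $O(d\log(1/\delta))$ applications, each of which adds $O(1)$ bits to the endpoints of one side.

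Fix coordinate $j$ at the midpoint of that side. The remaining components of $\Phi$ define a $(1-\gamma)$-contraction of the cube of dimension $d-1$. Its fixed point $y'$ satisfies
$$\|y'-y_{-j}\|_p\le(1-\gamma)\big(\delta+\|y'-y_{-j}\|_p\big).$$
So the vector formed by $y'$ and the fixed coordinate is within distance $\delta+\delta(1-\gamma)/\gamma=\delta/\gamma$ of $y$.

Repeat the procedure for this smaller contraction. After $d$ stages every coordinate is fixed, and the resulting point $x\in[0,1]^d$ satisfies $\|x-y\|_p\le d\delta/\gamma=\varepsilon/8$. By (1), $\|f(x)-x\|_p\le\varepsilon$. ∎
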